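\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\def\R{{\mathbb R}}
\def\boA{{\cal A}}
\def\boE{{\cal E}}
\def\boL{{\cal L}}
\def\boM{{\cal M}}
\def\boS{{\cal S}}
\def\dv{{\rm div}\,}
\def\cqfd{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{example}{Example}
\newtheorem{convention}{Convention}
\begin{document}
\title{Necks do not accumulate between two minimal sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\em Abstract : we prove that a stationary integral 2-varifold in $\R^3$ is a
branched minimal surface near any point where some tangent cone is a double plane.
We deduce that limits of minimal surfaces of arbitrary genus are branched minimal
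surfaces wherever their density is less than three, and that the isolated
singularity conjecture of Gulliver and Lawson holds below that density.}

\section{Introduction}
Opening nodes produces minimal surfaces made of almost flat sheets joined by small
necks \cite{traizet1}. Traizet \cite{traizet2} has extended the underlying function
theory to infinitely many nodes, and this yields minimal surfaces of infinite genus
\cite{morabito}. In these examples, a bounded region of space contains only finitely
many necks. One may wonder whether this is a limitation of the method or a property
of minimal surfaces. In its simplest form, the problem reads :

\medskip

{\em Can two minimal sheets be joined by infinitely many necks which accumulate at a
point ?}

\medskip

We prove that they cannot. This is the first unsolved case of two classical problems.

\medskip

The first one is the conjecture of Gulliver and Lawson (see \cite{meeks-perez}) that
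a minimal surface, properly embedded in a punctured ball of $\R^3$, extends smoothly
across the puncture. It is known if the surface is stable \cite{gulliver}, has finite
topology \cite{choi}, or has second fundamental form bounded by $C/|x|$ \cite{mpr}.
Without such assumptions, it is known when the density at the puncture is one, by
Allard's theorem \cite{allard}. We prove it when the density is less than three
(corollary \ref{corollary1}). Our method leaves the higher densities open.

\medskip

The second problem is to describe a stationary integral varifold at a point where it
is tangent to a plane of multiplicity two. The existing structure theorems rule out
necks by hypothesis : they assume stability \cite{wick}, or that the varifold is a
two-valued graph \cite{hirsch}, or a topological condition in the regions of density
less than two \cite{bmw}. For general stationary integral varifolds, the recent
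preprint \cite{openai} shows that the singular set has codimension at least one. This
does not exclude a point where necks accumulate. We give the complete local picture
for surfaces in $\R^3$, with no extra hypothesis. This is theorem \ref{theorem1}, our
main result.

\medskip

The proof goes as follows. The distance between the two sheets is modeled on a
function $w$ such that $(\partial w)^2$ is holomorphic (section
\ref{section-sheets}). A neck cannot be in equilibrium where $w$ is harmonic with
nonzero gradient (section \ref{section-isolated}). Necks may form a chain along a
zero line of $w$, but then the distance between the sheets is asymptotically constant
along the chain, however small it is (section \ref{section-chains}). Finally, the
sheets cannot have a contact of infinite order (section \ref{section-decay}). So near
a double point, the necks lie along finitely many rays. Along each ray the sheets
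would have to stay apart, whereas they meet at the origin.

\medskip

The closest earlier work is the paper of Bi \cite{bi}, who classifies the properly
embedded minimal surfaces with density two {\em at infinity}. For smooth surfaces
close to a plane, he proves that $(\partial w)^2$ is holomorphic by means of a lemma
of Delort \cite{delort}. Proposition \ref{prop-sheets} follows his argument. The
quantity $\int N_t^2$ of section \ref{section-chains} also appears in \cite{bi}. The
force in section \ref{section-isolated} is the one in the balancing condition of
\cite{traizet1}. Section \ref{section-decay} is a Carleman type version of Almgren's
frequency and center manifold argument \cite{almgren}. What has to be added there is
a control of the errors created by the necks.

\section{Statement of the results}
All varifolds in this paper are integral, two dimensional, and live in an open subset
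of $\R^3$, see \cite{simon}. The area measure of $V$ is denoted $\|V\|$, and $\int_V$
means integration against it. The density of a stationary varifold at $p$ is the limit
of the mass ratio $\|V\|(B(p,r))/\pi r^2$ as $r\to 0$.

\begin{definition}
A varifold is {\em classical} at a point $p$ of its support if, in a neighborhood of
$p$, it is an embedded minimal disk, or the sum of two embedded minimal disks
(possibly equal), or a minimal disk with a single branch point, located at $p$ and of
multiplicity two.
\end{definition}

\begin{theorem}
\label{theorem1}
If one tangent cone of a stationary varifold $V$ at $p$ is a plane of multiplicity
two, then $V$ is classical at $p$.
\end{theorem}

We call $V$ a {\em cycle mod 2} if the chain obtained by reducing its multiplicities
mod 2 has no boundary. Properly immersed minimal surfaces are cycles mod 2. By a
theorem of White \cite{white}, a varifold limit of stationary cycles mod 2 is again
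one. So the next theorem applies to all limits of minimal surfaces with locally
bounded area, whatever their genus.

\begin{theorem}
\label{theorem2}
A stationary varifold which is a cycle mod 2 is classical at every point of its
support where the density is less than three.
\end{theorem}

\begin{corollary}
\label{corollary1}
Let $M$ be a minimal surface, properly embedded in $B(0,1)\setminus\{0\}$. If
$\liminf_{r\to 0}{\rm Area}(M\cap B(0,r))/\pi r^2<3$, then the closure of $M$ in
$B(0,1)$ is a smooth embedded minimal surface.
\end{corollary}

\begin{example}\em
The number three in theorem \ref{theorem2} is optimal. Karcher's saddle towers with
six wings \cite{karcher} are built from convex equilateral hexagons. Shrinking one
whose hexagon is not centrally symmetric, we obtain six half-planes with a common
boundary which do not form three planes.
\end{example}

\begin{example}\em
Theorem \ref{theorem1} fails for varifolds with bounded mean curvature. Brakke
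(\cite{brakke}, section 6.1) joins two sheets by infinitely many necks in that class.
\end{example}

Theorem \ref{theorem2} and corollary \ref{corollary1} use the following result, in the
case where the tangent cone consists of two distinct planes. Theorem \ref{theorem1}
does not.

\begin{theorem}[Bi \cite{bi}]
\label{theorem-bi}
A connected, properly embedded minimal surface in $\R^3$ whose density at infinity is
two is a catenoid or a singly periodic Scherk surface.
\end{theorem}

\section{Preliminaries}
\begin{convention}
Most statements concern sequences indexed by $j$. We omit the index and pass to
subsequences freely. The letter $C$ stands for constants independent of $j$, and
$o(1)$ refers to $j\to\infty$.
\end{convention}
We write $x=(z,x_3)$ and $\partial=\partial/\partial z$. The disk of center $0$ and
radius $r$ in $\R^2$ is $D_r$, and $kD$ is the disk $D$ enlarged $k$ times. ``Over
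$U$'' means in $U\times\R$. The monotonicity formula, the constancy theorem, Allard's
compactness and regularity theorems \cite{allard,simon} and the standard elliptic
estimates \cite{gt} are used without comment.

\subsection{The stress tensor}
Let $F(p)=\sqrt{1+|p|^2}$ and $\boM u=\dv DF(\nabla u)$. A function $g$ is
{\em minimal} if $\boM g=0$. The linearized operator is
$\boL_g v=\dv(D^2F(\nabla g)\nabla v)$. Let $\|\cdot\|_*$ be the $C^{3,1/2}$ norm on
a closed disk. If $g$ is minimal with $\|g\|_*\leq C$, and $J$ is a small solution of
$\boL_gJ=0$, the implicit function theorem gives a minimal $g'$ such that
\begin{equation}
\label{eq-ift}
\|g'-g-J\|_*\leq C\|J\|_*^2.
\end{equation}

Consider vector fields $X=(\xi,\eta)\in\R^2\times\R$ which depend only on $z$ and have
compact support in $z$. The first variation of a varifold can be written
$\delta V(X)=\int DX:dT_V$, where $T_V$ is a matrix valued measure on the plane. For
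the graph of $u$, it is $T(\nabla u)\,dz$ with
$$DX:T(p)=F(p)\,\dv\xi+DF(p)\cdot(\nabla\eta-D\xi^{T}p).$$
The quadratic term of $T$ at $p=0$ is given by
$DX:Q(p)=\frac12|p|^2\dv\xi-p\cdot D\xi^Tp$. So $Q(p)$ is a symmetric, trace free
$2\times 2$ matrix, which is a linear function of $(p_1-ip_2)^2$. We write $Q(p,p')$
for its polar form.

If $u$ is smooth, then
$\int DX:T(\nabla u)=\int DF(\nabla u)\cdot\nabla(\eta-\xi\cdot\nabla u)$.
Differentiating at a minimal function $g$, we get for all Lipschitz $v$
\begin{equation}
\label{eq-linear}
\int DX:\big(T(\nabla g)+T'(\nabla g)\nabla v\big)
=\int D^2F(\nabla g)\nabla v\cdot\nabla(\eta-\xi\cdot\nabla g).
\end{equation}
Given minimal functions $g_1,g_2$ and Lipschitz functions $v_1,v_2$, define the
{\em remainder}
$$R=T_V-\sum_{i=1}^2\big(T(\nabla g_i)+T'(\nabla g_i)\nabla v_i\big)\,dz.$$
If $V$ is stationary, then
\begin{equation}
\label{eq-R}
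\sum_{i=1}^2\int D^2F(\nabla g_i)\nabla v_i\cdot\nabla(\eta-\xi\cdot\nabla g_i)
+\int DX:dR=0.
\end{equation}

\subsection{Distance to a minimal graph}
Let $V$ be stationary. For a function $f$ on $\R^3$, let $\nabla^Vf$ be its tangential
gradient and $\Delta_Vf$ the tangential divergence of $\nabla f$. We recall the mean
value formula, for balls $B_r\subset B_{r'}$ centered at the origin (all integrals on
balls are against $\|V\|$) :
\begin{equation}
\label{eq-mean}
\frac{1}{r'^2}\int_{B_{r'}}f-\frac1{r^2}\int_{B_r}f
=\int_{B_{r'}\setminus B_r}f\frac{|x^\perp|^2}{|x|^4}
+\int_r^{r'}\frac{d\varrho}{2\varrho^3}\int_{B_\varrho}(\varrho^2-|x|^2)\Delta_Vf.
\end{equation}
Let $y$ be the signed distance to the graph of a minimal function $\sigma$, whose
principal curvatures are bounded by $\kappa$. The {\em tilt} is $\tau=|\nabla^Vy|$.
Since $\Delta y=O(\kappa^2y)$ and $D^2y(\nabla y,\cdot)=0$, we have, where
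$\kappa|y|$ is small,
\begin{equation}
\label{eq-y}
|\Delta_Vy|\leq C(\kappa^2|y|+\kappa\tau^2),\qquad
\Delta_Vy^2\geq\tau^2-C\kappa^2y^2.
\end{equation}
Hence for any cutoff function $\zeta$, any $x$ in the support and small $\kappa r$,
\begin{equation}
\label{eq-height}
\int_V\zeta^2\tau^2\leq C\int_Vy^2(|\nabla\zeta|^2+\kappa^2\zeta^2),\qquad
y(x)^2\leq \frac{C}{r^2}\int_{B(x,r)}y^2.
\end{equation}
By the lower bound on mass ratios, $y$ is uniformly small as soon as it is small in
$L^2(\|V\|)$.

\subsection{Lipschitz approximation}
Assume that $V$ has bounded mass ratios and lies, over a disk of radius $r$, within
$\epsilon r$ of a plane of bounded slope. If $\epsilon$ is small, $V$ is close to this
plane counted with an integer multiplicity. We call this integer the {\em number of
sheets}. It is the same for overlapping disks of comparable radii.

\begin{lemma}
\label{lemma-lip}
There exist $\epsilon_0>0$ and $C$ with the following property. Let $V$ be stationary
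over $U$, with two sheets, and within vertical distance $h$ of the graph of an
$\epsilon_0$-Lipschitz function $\sigma$. Then there are locally 1-Lipschitz
functions $u^-\leq u^+$ with $|u^\pm-\sigma|\leq h$ such that
$$\beta(D)\leq C\,\|V\|\big(\{|\nabla^Vx_3|>\epsilon_0\}\cap(2D\times\R)\big)$$
for all disks $D$ of radius at least $Ch$ with $2D\subset U$. Here $\beta$ is the
projection on the plane of the total variation of
$V-{\rm graph}\,u^+-{\rm graph}\,u^-$.
\end{lemma}
Proof. We use the approximation theorem of Almgren, Brakke and Menne
(\cite{brakke}, section 5.4, and \cite{menne}). For each $\lambda>0$ there is an
$\epsilon_1>0$ such that a stationary varifold which is close enough to a double
horizontal disk agrees, over a smaller disk, with two $\lambda$-Lipschitz graphs up to
a mass $C\|V\|(B)$. Here $B$ is the set of centers of the balls on which the mean
value of $|\nabla^Vx_3|$ exceeds $\epsilon_1$. By the Besicovitch covering theorem,
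$\|V\|(B)\leq C\|V\|(\{|\nabla^Vx_3|>\epsilon_1/2\})$.

Apply this with $\lambda=\frac12$ on disks of radius $Kh$, where $K$ is a large
constant. Truncate the functions at $\sigma\pm h$ and patch them with a partition of
unity. This adds at most $C/K$ to their gradient. \cqfd

\section{Two sheets close to each other}
\label{section-sheets}
\begin{hypothesis}
\label{hyp1}
Over the compact subsets of a connected open set $U\subset\R^2$, the stationary
varifolds $V$ converge to the horizontal plane with multiplicity two, the minimal
functions $\sigma$ converge smoothly to $0$, and $|x_3-\sigma|=O(h)$ on the support of
$V$, where $h\to 0$.
\end{hypothesis}

\begin{proposition}
\label{prop-sheets}
Assume hypothesis \ref{hyp1}. There exist a harmonic function $m$ and a locally
Lipschitz subharmonic function $w\geq 0$ such that $(\partial w)^2$ is holomorphic
and, for a subsequence, the following holds over compact subsets of $U$. Let
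$Y=(x_3-\sigma)/h-m$.
\begin{enumerate}
\item $|Y|\leq w+o(1)$ on the support of $V$.
\item For each $\delta>0$, the parts of $V$ where $Y>\delta$ and $Y<-\delta$ are
smooth graphs over open sets, with multiplicity one and slope $o(1)$. Over a point
where both are defined, the support has no other point. Extend them by
$\sigma+h(m\pm\delta)$ to functions $\bar u^\pm$. Then $(\bar u^\pm-\sigma)/h$
converges weakly in $H^1$ to $m\pm\max(w,\delta)$.
\item The mass of $\beta$ is $o(h^2)$, and so is $\|V\|(\{\tau>\epsilon\})$ for each
$\epsilon>0$.
\item The functions $v^\pm=(u^\pm-\sigma)/h$ converge weakly in $H^1$ to $m\pm w$, and
$(\partial v^\pm)^2\to(\partial(m\pm w))^2$ as distributions.
\end{enumerate}
\end{proposition}
Proof. By \eqref{eq-height}, $\int_V\tau^2=O(h^2)$. So $\beta=O(h^2)$ and $v^\pm$ are
bounded in $H^1$. Call their weak limits $m\pm w$. In \eqref{eq-R}, take
$g_1=g_2=\sigma$, $v_1=hv^+$ and $v_2=hv^-$. Then $R=O(h^2)$, and the choice $\xi=0$
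shows that $m$ is harmonic. The function $Y'=y/h-m$ differs from $Y$ by $o(1)$, and by
\eqref{eq-y}
\begin{equation}
\label{eq-Y}
|\Delta_VY'|\leq o(1)(1+\tau^2/h).
\end{equation}
The integral of $\tau^2$ on a ball of radius $\varrho$ is at most
$C\min(\varrho^2,h^2)$. So the last term of \eqref{eq-mean} is $o(1)$ for $f=Y'$,
uniformly in $r$.

\medskip

1) Let $x$ be a sequence of points of the support. With a logarithmic cutoff,
\eqref{eq-height} gives $\int_{B(x,Kh)}\tau^2=o(h^2)$ for each $K$. The mass ratios
are at most $2+o(1)$. Hence $(V-x)/h$ converges to the sum of one or two horizontal
planes. Suppose there are two, possibly equal, and let $Y_1,Y_2$ be the limits of $Y'$
on them. Apply \eqref{eq-mean} at $x$ with $f=Y'$, $r=Kh$ and $r'$ fixed. The left
side tends to $-\pi(Y_1+Y_2)+O(K^{-2})$. The right side is $O(K^{-2})+o(1)$, because
the mass ratio varies by no more than this between the two radii. So $Y_1+Y_2=0$.

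Thus if $Y(x)\geq\delta$, the plane through $x$ has multiplicity one, and the other
plane, if any, lies in $\{Y\leq-\delta\}$. With Allard's theorem, this proves the
first two sentences of point 2.

\medskip

2) Let $\chi$ be the truncation at $\pm\delta$. The first variation along
$\zeta\chi(Y')\nabla Y'$ and \eqref{eq-Y} give
\begin{equation}
\label{eq-slab}
\int_{\{|Y'|<\delta\}}\zeta\,|\nabla^VY'|^2\,d\|V\|\leq C\delta.
\end{equation}
By step 1, the set $\{\tau>\epsilon\}$ lies in this slab, and there
$|\nabla^VY'|\geq\epsilon/2h$. Since $\delta$ is arbitrary, point 3 follows, using
lemma \ref{lemma-lip} for $\beta$.

\medskip

3) Let $\bar v=(\bar u^+-\sigma)/h$. It agrees with $\max(v^+,m+\delta)$ outside a set
of measure $o(h^2)$, and both have gradient $O(1/h)$. So they differ by $o(1)$ in
$H^1$, which completes point 2. Locally, $\bar u^+$ is either $\sigma+h(m+\delta)$ or
the maximum of this function and a minimal one, so $\boM\bar u^+\geq-o(h)$. All slopes
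being $o(1)$, $\Delta\bar v$ is the sum of a positive measure and a term which tends
to $0$ in $H^{-1}$. So $\bar v$ differs from a subharmonic function by $o(1)$ in
$H^1$.

Delort's lemma \cite{delort} states that if subharmonic functions $f_j$ in a plane
domain converge to $f$ weakly in $H^1_{\rm loc}$, then
$(\partial f_j)^2\to(\partial f)^2$ as distributions. It applies to $\bar v$. By step
1, $v^+\geq m-\delta$ outside a set of measure $o(h^2)$, so \eqref{eq-slab} gives
$\int|\nabla(\bar v-v^+)|^2\leq C\delta+o(1)$. We let $\delta\to 0$ and argue likewise
for $v^-$. This proves point 4 and shows that $w$ is subharmonic.

\medskip

4) By point 3, $R=h^2(Q(\nabla v^+)+Q(\nabla v^-))\,dz+o(h^2)$. Take
$\eta=\xi\cdot\nabla\sigma$ in \eqref{eq-R} and pass to the limit. We find that
$(\partial(m+w))^2+(\partial(m-w))^2$ is holomorphic. So $(\partial w)^2$ is
holomorphic, and $w$ is locally Lipschitz.

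Finally, apply \eqref{eq-mean} with $r\to0$ to smooth convex approximations of
$\max(\pm Y',0)$. We obtain that $|Y(x)|$ is at most the mean value of $w$ on the disk
of center $z$ and radius $r'$, plus $o(1)$. Point 1 follows. \cqfd

\begin{remark}
\label{remark-m}
\em The function $w$ does not depend on the choice of $\sigma$. On a relatively compact
disk of $U$, we may replace $\sigma$ by the minimal function with the boundary values
of $\sigma+hm$. Then $m=0$.
\end{remark}

We shall need a version of point 3 in which the height does not appear.

\begin{lemma}
\label{lemma-cubic}
For each $\epsilon>0$ there is a $\delta>0$ with the following property. Let $V$ be
stationary in $B(0,2)$ with all mass ratios at most $5/2$. If
$E=\int_{B(0,2)}|\nabla^Vx_3|^2\leq\delta$, then
$\int_{B(0,1)}|\nabla^Vx_3|^3\leq\epsilon E$.
\end{lemma}
Proof. Take $\sigma=0$ and a sequence with $E\to0$. It suffices to prove that
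$\|V\|(\{\tau>\epsilon\})=o(E)$ locally, for each $\epsilon$. The limit consists of
horizontal disks of multiplicity one or two. Near the former, $\tau\to0$ uniformly.
Near the latter, apply lemma \ref{lemma-lip}. After a vertical translation, the mean
values of $u^\pm$ are $\pm c$. The Poincar\'e inequality gives
$\int(u^\pm\mp c)^2\leq CE$. So hypothesis \ref{hyp1} holds with $h=c+\sqrt E$, by
\eqref{eq-height}. If $h^2=O(E)$, we conclude by point 3.

Otherwise $m=0$, $w=1$, and the slab $|x_3|<h/2$ has mass at most $CE/h^2$. Fix a small
$\delta'$. Let $\chi(x_3)$ be odd, equal to $x_3$ on $[0,\delta'h]$, affine on
$[\delta'h,h/2]$ and zero beyond. The first variation along $\zeta\chi e_3$ gives
$$\int_{\{|x_3|<\delta'h\}}\zeta\tau^2\,d\|V\|
\leq C\delta'E+C\delta'h\sqrt{E}\sqrt{E/h^2}\leq C\delta'E.$$
Outside this thinner slab, $\tau\to0$ by point 2. \cqfd

\begin{lemma}
\label{lemma-convex}
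Let $w\not\equiv0$ be as in proposition \ref{prop-sheets}, on a disk centered at $0$,
and let $I(r)=2r^{-2}\int_{D_r}w^2$. Then $\log I$ is a convex function of $\log r$.
If $I$ is proportional to $r^{2\alpha}$ on an interval $(r_1,r_2)$, with $\alpha>0$,
then $2\alpha$ is an integer, $\alpha\geq1$, and up to a rotation $w$ is a multiple of
$|{\rm Im}\,z^\alpha|$ in $D_{r_2}$.
\end{lemma}
Proof. Denote by $\langle\cdot\rangle$ the mean value on the circle $|z|=r$ and by a
dot the derivative in $\log r$. Let $J=\langle w^2\rangle$. Since
$\langle z^2(\partial w)^2\rangle=0$, we have
$r^2\langle|\nabla w|^2\rangle=2\langle\dot w^2\rangle$. Hence
$$\ddot J=4\langle\dot w^2\rangle+2r^2\langle w\Delta w\rangle\geq\dot J^2/J.$$
So $\log J$ is convex. By H\"older's inequality, so is the logarithm of
$I(r)=4\pi\int_0^1J(\lambda r)\lambda\,d\lambda$. In the case of equality,
$\dot w=\alpha w$ and $w\Delta w=0$ in $D_{r_2}$. Then $(\partial w)^2$ is a nonzero
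multiple of $z^{2\alpha-2}$, and $w$ is harmonic where it is positive. The conclusion
follows. \cqfd

\section{Balancing of the necks}
\label{section-isolated}
A single neck is too small to be detected by $w$. The next result provides the missing
information.

\begin{proposition}
\label{prop-isolated}
In the setting of proposition \ref{prop-sheets}, assume that $w$ is positive and
harmonic near $z_0$, and that $\nabla w(z_0)\neq0$. Then for large $j$, over a fixed
neighborhood of $z_0$, $V$ is the sum of the graphs of two minimal functions
$\sigma+h(m\pm w)+o(h)$.
\end{proposition}
Proof. We normalise so that $z_0=0$, $m=0$, $w>2$ and $\partial_1w>0$ on
$\overline{D}_3$. Let $\bar u^\pm$ be the functions of point 2 for $\delta=1$, and
$K^\pm=\{\bar u^\pm=\sigma\pm h\}$. By Sard's theorem, after a slight change of $h$,
$V$ meets the graphs of $\sigma\pm h$ transversally. The measures
$\mu^\pm=\pm\boM\bar u^\pm$ are positive and supported on $\partial K^\pm$. Let
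$\mu=\mu^++\mu^-$. Since $w$ is harmonic, $\mu_0:=\mu(D_{5/2})=o(h)$.

It suffices to prove that $\mu(D_1)=0$. Indeed, $\bar u^\pm$ are then minimal in
$D_1$, so $(\bar u^\pm-\sigma)/h\to\pm w$ smoothly, and point 2 applies. We may assume
that $\mu_0>0$. Define
$$\mu_k=2^{-k}\mu_0,\qquad \ell_k=(\mu_k/h)^{1/10},\qquad
\lambda_0=2,\qquad \lambda_{k+1}=\lambda_k-2\ell_k.$$
All $\lambda_k$ are $2-o(1)$. We prove by induction that
$\mu(D_{\lambda_k})\leq\mu_k$. Assume this up to the rank $k$. The estimates below are
uniform in $k$.

\medskip

1) Modify $F$ for $|p|\geq1$ so that $\boM$ is uniformly elliptic. Let $g_k^\pm$ solve
$\boM g=0$ in $D_{\lambda_k}$ with the boundary values of $\bar u^\pm$, and define
$g^\pm_{-1}$ likewise in $D_{5/2}$. The function $v=\pm(g_k^\pm-\bar u^\pm)$ is the
potential of $\mu^\pm$ for a uniformly elliptic operator in divergence form. Therefore
\begin{equation}
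\label{eq-potential}
\|v\|_{L^2}+\|\nabla v\|_{L^1}\leq C\mu_k,\qquad
\int_{\{v\leq\delta\}}|\nabla v|^2\leq C\delta\mu_k\quad\mbox{for all }\delta>0.
\end{equation}
By the maximum principle $0\leq v\leq Ch$, so $\int|\nabla v|^2\leq Ch\mu_k$. The
difference $g_k^\pm-g_{k-1}^\pm$ is $O(\mu_k)$ in $L^2(D_{\lambda_k})$, hence
$O(\mu_k\ell_k^{-3})$ in $C^2(D_{\lambda_k-\ell_k})$. These errors sum to $o(h)$. So
$g_k^\pm=\sigma\pm hw+o(h)$ in $C^2(D_{\lambda_k-\ell_k})$, and $g_k^\pm$ is minimal
there. In that disk $v\geq h/2$ on $K^\pm$, so $K^\pm$ has area $O(\mu_k^2/h^2)$.

By \eqref{eq-potential}, for most $\lambda\in(\lambda_{k+1},\lambda_k-\ell_k)$ we have
$v\leq C\mu_k/\ell_k=o(h)$ on $\partial D_\lambda$. Among these we can choose
$\lambda$ such that, for both signs,
\begin{equation}
\label{eq-circle}
\int_{\partial D_\lambda}|\nabla v|^2\leq C\mu_k^2/\ell_k^2=o(h\mu_k).
\end{equation}
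This circle does not meet $K^\pm$. From now on we work over $D_\lambda$.

\medskip

2) Let $W$ be the part of $V$ where $|x_3-\sigma|\leq h$, and $W'$ the sum of the
graphs of $\sigma\pm h$ over $K^\pm$. Both have compact support over $D_\lambda$, and
$W-W'=V-{\rm graph}\,\bar u^+-{\rm graph}\,\bar u^-$. The first variation of the graph
of $\bar u^\pm$ is a vector measure $f^\pm$, carried by its edge over
$\partial K^\pm$, of mass at most $C\mu_k$. For any vector field $X$ on $\R^3$,
$$\delta W(X)-\delta W'(X)=-\int X\cdot d(f^++f^-).$$
The choice $X=x$ shows that $W$ and $W'$ have mass $O(\mu_k+\mu_k^2/h^2)$. On $W'$ we
have $\tau=O(h)$. So the choice $X=y\nabla y$ and \eqref{eq-y} give
$$\int_{W+W'}(\tau^2+y^2)\leq Ch\mu_k.$$

Now take a divergence free tangent field on the graph of $\sigma$ which converges
smoothly to $e_1$, for instance the rotated gradient of $x_2$. Extend it to a field $X$
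whose components in Fermi coordinates do not depend on $y$. Then $DX=o(1)$. In these
coordinates the metric is $g_y+dy^2$, and the area element of $g_y$ is $1+Ky^2$ times
that of $g_0$, where $K$ is the Gauss curvature. So the divergence of $X$ in $\R^3$ is
$o(y^2)$, and the symmetric part of $DX$ vanishes on $\nabla y$. Hence the tangential
divergence of $X$ on any plane is $o(y^2+\tau^2)$, and
\begin{equation}
\label{eq-force}
\int X\cdot d(f^++f^-)=o(h\mu_k).
\end{equation}

\medskip

3) We compute this force in another way. Let $(\xi,\eta)(z)=X(z,\sigma(z)\pm h)$ and
$\varphi=\eta-\xi\cdot\nabla g_k^\pm$. Then $\varphi=\mp h(\partial_1w+o(1))$ and
$\nabla\varphi=o(1)$. Let $\zeta$ be a radial cutoff, close to the characteristic
function of $D_\lambda$. By \eqref{eq-linear} and Taylor's formula,
\begin{eqnarray*}
\int X\cdot df^\pm&=&\int D(\zeta\xi,\zeta\eta):T(\nabla\bar u^\pm)\\
&=&\int DF(\nabla\bar u^\pm)\cdot\nabla(\zeta\varphi)
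+O\Big(\int(o(1)+|\nabla\zeta|)|\nabla v|^2\Big).
\end{eqnarray*}
The first term is $\mp\int\varphi\,d\mu^\pm$. The second is $o(h\mu_k)$ by
\eqref{eq-circle}. So \eqref{eq-force} becomes
$\int_{D_\lambda}(\partial_1w+o(1))\,d\mu=o(\mu_k)$. Hence
$\mu(D_\lambda)\leq\mu_k/2$, which completes the induction. \cqfd

\section{Chains of necks}
\label{section-chains}
We now consider two sheets which cross each other. In this section $z=(t,s)$.

\begin{hypothesis}
\label{hyp2}
The function $w_0$ is harmonic near $\overline D_2$, vanishes for $s=0$, and
$\partial_sw_0>0$. The functions $g_1,g_2$ are minimal on $\overline D_2$, and
$$\|g_1+g_2\|_*\to0,\qquad\|(g_1-g_2)/2\theta-w_0\|_*\to0$$
for some positive numbers $\theta$. The varifolds $V$ are stationary over $D_2$, have
bounded mass, and lie within vertical distance $o(\theta)$ of the union of the two
graphs. Away from $s=0$, they have one sheet near each graph. Moreover,
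\begin{itemize}
\item[(A)] either $\theta\to0$,
\item[(B)] or $\theta\leq1$ is fixed, $w_0=s$, and $V$ is a cycle mod 2.
\end{itemize}
\end{hypothesis}

We measure the opening of the necks as follows. Let $\rho\to0$ and consider a blow-up
$(V-x)/\rho$, where $x=(z,x_3)$. In case (A), we say that it has {\em offset} $c$ if it
satisfies hypothesis \ref{hyp1} on $\R^2$ with $h=\theta$, and
$$w=c+a|s-b|,\qquad a=\lim\partial_sw_0(z),\quad b\in\R.$$
In case (B), the offset is $0$ if the limit is a sum of two planes. If the limit is a
Scherk surface, periodic in $t$, the offset is the integral of $N_t^2$ per unit of
length in $t$, where $N$ is the unit normal. It is then positive.

\begin{proposition}
\label{prop-chain}
Assume hypothesis \ref{hyp2}. For a subsequence, one of the following holds over
$D_1$.
\begin{enumerate}
\item $V$ is the sum of two minimal graphs.
\item There are $\rho\to0$, a number $c>0$ and Lipschitz curves $\gamma$ converging to
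$\{s=0\}$ with these properties. At distance $d\geq C\rho$ from $\gamma$, $V$ is the
sum of two smooth graphs, at least $\theta d/C$ apart. Every sequence of blow-ups at
scale $\rho$, centered at points of the support within $O(\rho)$ of $\gamma\times\R$,
has a subsequence with offset $c$.
\end{enumerate}
\end{proposition}
The point is that $c$ is the same all along the curve, although $\rho$ may tend to $0$
arbitrarily fast.

\medskip

\noindent Proof. 1) {\em Choice of $\rho$.} Say that $V$ is $\rho$-thin over a disk,
relative to a pair of minimal functions $g_i$, if it lies within vertical distance
$\theta\rho$ of the graphs of $g_1+f_1$ and $g_2+f_2$, for some functions $f_i$ of
$C^{1/4}$ norm at most $\theta\rho^{3/4}$. By hypothesis, $V$ is $\rho_0$-thin over
$D_{3/2}$ for some $\rho_0\to0$.

Suppose that $V$ is $\rho$-thin over $D_\lambda$ and let $\ell=\rho^{1/30}$. We try to
find a new pair, within $\theta\rho^{1/2}$ of the old one for $\|\cdot\|_*$, relative
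to which $V$ is $\frac\rho2$-thin over $D_{\lambda-4\ell}$. We repeat this as long as
possible. In all, the radius changes by $o(1)$ and the pair by $o(\theta)$, so
hypothesis \ref{hyp2} persists on the smaller disks. If the process never stops, $V$ is
supported over $D_1$ in two minimal graphs. The multiplicity is one on each of their
four halves, so we have the first conclusion.

Otherwise, let $\rho,\ell,\lambda,g_i,f_i$ be the data at which the process stops. We
work in $D_{\lambda-\ell}$ and prove the second conclusion.

\medskip

2) {\em The wings.} Mollify $f_i$ at the scale $K_0\rho$, where $K_0$ is a large
constant. The result $\tilde f_i$ has gradient at most $C\theta K_0^{-3/4}$. So the set
$g_1+\tilde f_1=g_2+\tilde f_2$ is a curve $s=\gamma(t)$ with $|\gamma'|\leq\frac12$.
It lies within $C\rho^{3/4}$ of the curve $g_1=g_2$. Let $d=|s-\gamma(t)|$. For a large
constant $K_1$, we call $\{d<K_1\rho\}$ the {\em core}, and its complement the
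{\em wings}.

On the wings, the functions $g_i+f_i$ are at least $\theta d/C$ apart, so $V$ splits in
two. Over a disk of radius $r=\min(d,\ell)/4$, the $i$-th part lies within
$C\theta\rho^{3/4}r^{1/4}$ of a vertical translate of the graph of $g_i$. It has one
sheet, by connectedness. So it is the graph of a minimal function $g_i+v_i$, and
\begin{equation}
\label{eq-wing}
|v_i-f_i|\leq\theta\rho,\qquad
|\nabla v_i|\leq C\theta\,\big(\rho/\min(d,\ell)\big)^{3/4}.
\end{equation}
In particular $v_i$ is $C\theta$-Lipschitz on the wings. We extend $v_i$ to the core
as follows. In case (B), we take a $C$-Lipschitz extension. In case (A), we take a
$C\theta$-Lipschitz extension of $v_1-v_2$, and we set
\begin{equation}
\label{eq-sum}
v_1+v_2=u^++u^--g_1-g_2.
\end{equation}
Here $u^\pm$ come from lemma \ref{lemma-lip} on $\{d<3K_1\rho\}$, with
$h=C\theta\rho$. In both cases $|v_i-f_i|\leq C\theta\rho$. Let $R$ be the
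corresponding remainder. On the wings, $|R|\leq C\sum|\nabla v_i|^2\,dz$.

\medskip

3) {\em The core.} Blow up at the scale $\rho$, at points of the support within
$O(\rho)$ of $\gamma\times\R$ and over $D_{\lambda-2\ell}$. We keep the same names for
the rescaled objects, and normalise $v_i$ by adding constants.

In case (A), apply proposition \ref{prop-sheets} with $h=\theta$ and with a translate
of $g_1$ as $\sigma$. Since $w$ is subharmonic with at most linear growth,
$\int_{D_r}|\nabla w|^2=O(r^2)$. So $(\partial w)^2$ is constant, and by
\eqref{eq-wing}, $\nabla w=\pm ae_s$ almost everywhere. Thus $w=c+a|s-b|$ with
$c\geq0$. The harmonic function $m+as$ is $O(1+|z|^{1/4})$, hence constant. Therefore
the limit of $v_i/\theta$ is constant on each wing. Across the core, it increases by
$2c$ for $i=1$ and by $-2c$ for $i=2$.

Expand $T$ to the second order at $p_0=\nabla(g_1+g_2)/2$, and let
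$p_1=\nabla(g_1-g_2)/2$. Thanks to \eqref{eq-sum}, the terms of order zero and one in
$R$ cancel. By point 3 of proposition \ref{prop-sheets}, up to a local error of mass
$o(\theta^2)$,
$$R=\big(Q(\nabla u^+-p_0)+Q(\nabla u^--p_0)-2Q(p_1)
-2Q(p_1,\nabla v_1-\nabla v_2)\big)\,dz.$$
Divide by $\theta^2$. By point 4, the first three terms cancel in the limit, because
$Q(\nabla w)=Q(ae_s)$. So $R/\theta^2$ converges weakly to $-2aQ(e_s,\nabla v)\,dz$,
where $v=\lim(v_1-v_2)/\theta$. This limit is symmetric and trace free. Its $tt$ entry
is $-a\,\partial_sv$, whose integral in $s$ is $-4ac$.

In case (B), the limit $V_\infty$ is a stationary cycle mod 2 whose cone at infinity
is the sum of the planes $x_3=\pm\theta s$. If it has a point of density two, it is a
translate of this cone. Otherwise it is a smooth embedded surface, by lemma
\ref{lemma-cone} below. It is connected, since two components would be disjoint planes.
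By theorem \ref{theorem-bi}, it is a Scherk surface.

Let $q_1=\theta$ and $q_2=-\theta$. The $i$-th sheet of $V_\infty$ is asymptotic to
$x_3=q_is+v_i^\pm$ as $s\to\pm\infty$. Apply the divergence theorem to the field
$(0,s,x_3)$ on $V_\infty\cap\{|s|<r\}$. Per unit of length in $t$, and up to an error
which tends to $0$ as $r\to\infty$, we get
$$\int_{V_\infty}(1+N_t^2)=\sum_{i=1}^2\Big(2r\sqrt{1+\theta^2}
+\frac{q_i(v_i^+-v_i^-)}{\sqrt{1+\theta^2}}\Big).$$
The right side is the integral of the $tt$ entry of
$\sum_i(T(\nabla g_i)+T'(\nabla g_i)\nabla v_i)$. The $tt$ entry of $T_{V_\infty}$
has integral $\int_{V_\infty}(1-N_t^2)$. So the limit of $R_{tt}$ has integral $-2c$
per unit of length, where $c$ is the offset.

We return to the original scale. In both cases, $R$ has mass $O(\theta^2\rho^2)$ on
each disk of radius $\rho$. With \eqref{eq-wing}, this gives in $D_{\lambda-2\ell}$
\begin{equation}
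\label{eq-carleson}
|R|(D)\leq C\theta^2\rho\,r\quad\mbox{ for each disk $D$ of radius } r\geq\rho.
\end{equation}

\medskip

4) {\em The offset is constant.} Consider two sequences of points of
$\gamma\cap D_{\lambda-3\ell}$, with abscissas $t_1,t_2$ and offsets $c_1,c_2$. Let
$\omega=(g_1-g_2)/2\theta$ and
$$\xi_0=\frac{(\partial_s\omega,-\partial_t\omega)}{|\nabla\omega|^2},\qquad
X_0=(\xi_0,\xi_0\cdot\nabla g_1).$$
The field $X_0$ is tangent to both graphs. It converges in $C^1$ to a horizontal
holomorphic field, which is constant in case (B). Let $\chi$ be a bump function of
integral one and $K$ a constant. Define $\phi$, with compact support, by
$$K\rho\,\phi'(t)=\chi\Big(\frac{t-t_1}{K\rho}\Big)-\chi\Big(\frac{t-t_2}{K\rho}\Big).$$
Let $\zeta$ be a cutoff equal to $1$ near $0$, with small support. We use \eqref{eq-R}
with $X=\phi(t)\zeta(\omega/\ell)X_0$. The first sum vanishes, so $\int DX:dR=0$. There
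are three terms.

The term where $\zeta$ is differentiated is $O(\theta^2(\rho/\ell)^{3/2})$ by
\eqref{eq-wing}, which is $o(\theta^2\rho)$. In the other two, the region $d>K'\rho$
contributes at most $(CK'^{-1/2}+o(1))\theta^2\rho$, again by \eqref{eq-wing}. So they
can be computed from step 3.

In the term with $DX_0$, a partition of unity splits the region $d\leq K'\rho$ into
$O(1/\rho)$ pieces. Each contributes $o(\theta^2\rho^2)$, uniformly, because step 3
holds for every sequence of centers. Indeed, in case (B), $DX_0\to0$. In case (A), the
derivative of a holomorphic field is orthogonal to the symmetric trace free matrices.

The term with $\phi'$ is $\theta^2\rho\,(4c_2-4c_1+o(1))$ in case (A), since
$\xi_0\to e_t/a$. In case (B), it is $\rho\,(2c_2-2c_1+O(1/K)+o(1))$. We conclude that
$c_1=c_2$. So for a subsequence, all offsets in $D_{\lambda-3\ell}$ have the same value
$c$.

\medskip

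5) {\em The offset is positive.} Assume that $c=0$. We show that the process of step 1
could have continued. In each blow-up, $v_i/\theta$ tends to the same constant on both
wings. Moreover, at the original scale, $V$ lies within $o(\theta\rho)$ of the two
corresponding translates of the graphs of $g_i$. In case (A), this follows from point 1
of proposition \ref{prop-sheets} near $s=b$ and from proposition \ref{prop-isolated}
elsewhere.

Let $K\to\infty$ so slowly that these statements hold uniformly on disks of radius
$K^3\rho$ centered on $\gamma$. Denote by a hat the mollification at the scale $K\rho$.
The core contributes $O(\theta\rho/K)$ to $\hat v_i$, and for $d\geq K^2\rho$,
\eqref{eq-wing} gives $\hat v_i-v_i=o(\theta\rho)$. So over $D_{\lambda-4\ell}$, $V$
lies within $o(\theta\rho)$ of the graphs of $g_i+\hat v_i$.

Given a test function $\varphi$, use \eqref{eq-R} with
$$\xi=-\varphi\,\frac{\nabla(g_1-g_2)}{|\nabla(g_1-g_2)|^2},\qquad
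\eta=\xi\cdot\nabla g_2,$$
and then exchange the indices. We obtain $\boL_{g_i}v_i=\dv G+G'$ in
$D_{\lambda-2\ell}$, for some measures with $|G|+|G'|\leq C|R|/\theta$. Extend the
coefficients of $\boL_{g_i}$ to $D_3$, and let $P_i$ be the Green potential of the right
side. The first and mixed second derivatives of the Green function are
$O(|z-z'|^{-1})$ and $O(|z-z'|^{-2})$. Summing \eqref{eq-carleson} over dyadic annuli
gives
$$|\hat P_i|\leq C\theta\rho|\log\rho|,\quad|\nabla\hat P_i|\leq\frac{C\theta}K,\quad
|\hat P_i(z)-\hat P_i(z')|\leq C\theta\rho\log\Big(2+\frac{|z-z'|}\rho\Big).$$
Hence the $C^{1/4}$ norm of $\hat P_i$ is $o(\theta\rho^{3/4})$.

The function $J_i=v_i-P_i$ solves $\boL_{g_i}J_i=0$ and is $O(\theta\rho^{3/4})$ in
$L^1$. So $\|J_i\|_*\leq C\theta\rho^{3/4}\ell^{-6}=C\theta\rho^{0.55}$ on
$D_{\lambda-3\ell}$. By \eqref{eq-ift}, there is a minimal $g_i'$ within
$\theta\rho^{1/2}$ of $g_i$ such that $g_i+\hat v_i=g_i'+\hat P_i+o(\theta\rho)$. Thus
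$V$ is $\frac\rho2$-thin relative to the pair $g_i'$, a contradiction. \cqfd

We have used the following known fact (compare \cite{meeks-wolf}, section 6).

\begin{lemma}
\label{lemma-cone}
A nonzero stationary cone which is a cycle mod 2 and has density less than three is
the sum of one or two planes.
\end{lemma}
Proof. Its link is a finite geodesic net \cite{allard-almgren}. The number of edges at
a vertex, counted with multiplicity, is even and less than six. Two or four unit
vectors of a plane with zero sum come in opposite pairs. So the link is a sum of great
circles. \cqfd

\section{Decay at a double point}
\label{section-decay}
In this section $V$ is a fixed stationary varifold, whose only tangent cone at the
origin is the double horizontal plane. We restrict it to a small cylinder in which
$|x_3|\leq|z|$ on the support. Let
$$\bar H(r)^2=\min_\sigma\;r^{-2}\int_{D_r\times\R}(x_3-\sigma)^2\,d\|V\|,$$
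where $\sigma$ ranges over the minimal functions on $D_r$ with $|\nabla\sigma|\leq1$.

\begin{proposition}
\label{prop-decay}
If $\bar H(r)=O(r^k)$ for all $k$, then $\bar H(r)=0$ for small $r$.
\end{proposition}
We assume that $\bar H>0$ and derive a contradiction. Let $r=|z|=e^{-t}$ and
$L(t)=-\log\bar H(r)$ for $t\geq t_0$, where $t_0$ is large. Then $L(t)/t\to\infty$.

\subsection{The weight}
For a large integer $j$, let $\Psi(x)=(x+\sqrt x)/j-1/x$. Choose $t_*$ at which
$\Psi(L(t))-t-1/t$ is within $1/j$ of its infimum. This infimum is finite and tends to
$-\infty$ with $j$. So $t_*\to\infty$, and $L_*=L(t_*)$ satisfies $L_*\leq2jt_*$. Put
$$N=1/\Psi'(L_*),\qquad \Theta=L_*^{0.9}/N,\qquad q=e^{-L_*}.$$
Then $L_*/6t_*\leq N\leq L_*^2$. So $N\to\infty$ and $L_*^{-1.1}\leq\Theta=o(t_*)$.
Define $\varphi$ by requiring that $\Psi(\varphi(t))-t-1/t$ be constant and
$\varphi(t_*)=L_*$. Since $\Psi'\geq1/j$,
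\begin{equation}
\label{eq-barrier}
L\geq\varphi-1,\qquad\mbox{and}\qquad
1/\varphi(t)\leq1/L_*+t_*-t\quad\mbox{for }t\leq t_*.
\end{equation}
For $|t-t_*|\leq3\Theta$, differentiation gives $\varphi=L_*+O(L_*^{0.9})$,
$\varphi'\sim N$ and $\varphi''\geq Nt_*^{-3}+\frac15N^2L_*^{-3/2}$. On this interval
let
$$\psi=\varphi-\frac{N^2(t-t_*)^2}{20L_*^{3/2}}.$$
Then $\psi\leq\varphi-L_*^{0.3}/80$ for $|t-t_*|\geq\Theta/2$, and
\begin{equation}
\label{eq-psi}
\psi'\sim N,\qquad\psi''\geq Nt_*^{-3}+\tfrac1{10}N^2L_*^{-3/2}.
\end{equation}
Let $r_*=e^{-t_*}$, $r_1=r_*e^{2\Theta}$ and $r_0=r_*e^{3\Theta}$, so
$r_0\leq e^{-t_*/2}$. We write $A\lesssim B$ if $A\leq q^{-o(1)}B$. For instance
$N\lesssim1$ and $1/(r_0-r_1)\lesssim1$. A quantity is {\em negligible} if it is
$O(\exp(-L_*^{1/4}))$.

\subsection{The center}
Let $\sigma$ achieve $\bar H(r_0)$. We first bound its derivatives. For
$\Theta\leq t_*-t\leq1$, \eqref{eq-barrier} gives
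$L(t)\geq\frac12(t_*-t)^{-0.9}-1$. Together with the hypothesis, this yields
$\bar H(r)\leq C_k(r-r_*)^k$ for $r\geq r_0$ and all $k$.

Let $d_i=2^i(r_0-r_*)$, up to a fixed size, and let $\sigma_i$ achieve
$\bar H(r_*+d_i)$. Over $D_{r_*+0.99d_i}$, $V$ has two sheets and lies within
$C_kd_i^k$ of the graph of $\sigma_i$, for all $k$. So $\sigma_i-\sigma_{i+1}$ is
$O(d_i)$ in $C^4(D_{r_*+0.9d_i})$. Summing, $\sigma$ is bounded in $C^4$ on
$D_{r_*+0.9d_0}$, a disk larger than $D_{r_1}$. The same comparison on the disks of
radii $2^{-i}r_0$ gives $|\nabla\sigma(0)|\leq Cr_0$, because the tangent plane is
horizontal.

Apply \eqref{eq-height} and lemma \ref{lemma-lip}, and let $v^\pm=u^\pm-\sigma$. On a
slightly smaller disk,
$$|x_3-\sigma|\lesssim q,\qquad \int_V\tau^2+\int|\nabla v^\pm|^2+\int d\beta\lesssim q^2.$$
By \eqref{eq-R} with $\xi=0$, $\boL_\sigma(v^++v^-)$ is the divergence of a measure of
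mass $\lesssim q^2$. So $(v^++v^-)/2$ differs from a solution $J$ of
$\boL_\sigma J=0$ by a function of $L^1$ norm $\lesssim q^2$. Using \eqref{eq-ift}, we
replace $\sigma$ by a minimal function close to $\sigma+J$. The bounds above still hold
on $D_{r_1}$, and now $\int(v^++v^-)^2\lesssim q^3$.

From now on, expressions in $v$ are summed over $v^+$ and $v^-$. The difference
$v^+-v^-$ does not depend on $\sigma$. So for $r\leq r_1$, up to errors $\lesssim q^3$,
\begin{equation}
\label{eq-L2}
r^2\bar H(r)^2/C\leq\int_{D_r}v^2\leq Cr^2\bar H(r)^2.
\end{equation}
Let $A=D^2F(\nabla\sigma)$, so $|A-I|+|\nabla A|\leq Cr_0$. Define
$$Z=-\frac{r^2Az}{Az\cdot z},\quad\dot v=Z\cdot\nabla v,\quad
d\mu=\frac{Az\cdot z}{r^4}\,dz,\quad|\nabla v|_A^2=A\nabla v\cdot\nabla v.$$
Then $\dot t=1$, $DZ=-I+O(r_0)$, and the divergence of $Z$ with respect to $\mu$ is
$O(r_0)$. We use the three measures
$$\nu=|\nabla v|^2dz,\qquad\boE=\beta+|\nabla v|^3dz,\qquad
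\boS=(\dot v+\psi'v)^2d\mu.$$
By \eqref{eq-barrier}, \eqref{eq-L2}, \eqref{eq-height} with a cutoff of width $r/N$,
and lemma \ref{lemma-lip}, we have for $|t-t_*|\leq\frac32\Theta$
\begin{equation}
\label{eq-upper}
r^{-2}\int_{D_r}v^2+\nu(D_r)+\boE(D_r)\leq CN^2e^{-2\varphi(t)}.
\end{equation}
Finally, take $\eta=\xi\cdot\nabla\sigma$ in \eqref{eq-R} and expand $T$ to the second
order at $\nabla\sigma$ :
\begin{equation}
\label{eq-inner}
\int\Big(\tfrac12|\nabla v|_A^2\,\dv\xi-A\nabla v\cdot D\xi^T\nabla v\Big)
=O\Big(\int(|\xi|+|D\xi|)\,d\boE+\int|\xi|\,d\nu\Big).
\end{equation}

\subsection{Estimate of the error on the necks}
The error $\boE$ has no reason to be negligible. We show that it is small compared with
$\boS$. The reason is that around a neck, the energy is much larger than the error, and
a definite part of it is radial. Let $\boA$ be the annulus $|t-t_*|\leq\Theta/2$, and
$$E=\int_\boA e^{2\psi}d\boE,\qquad S=\int_\boA e^{2\psi}d\boS.$$

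\begin{claim}
\label{claim-error}
Up to a negligible term, $E\leq o(1)\,S$.
\end{claim}
Proof. Let $D$ be a disk of radius $\ell=q^{1/10}$ centered in $\boA$, and
$\Lambda=(\boE+\boS+\ell\nu)(8D)$. Let $\tilde\nu$ be the projection of $\tau^2\|V\|$,
and $M(z)$ the supremum of $\tilde\nu(D')/\varrho^2$ over the disks $D'$ of center $z$
and radius $\varrho\leq\ell$. We first prove that
\begin{equation}
\label{eq-weak}
\lambda^2\,|\{M>\lambda^2\}\cap3D|\leq C\Lambda\qquad\mbox{for }\lambda\geq q^{1/2}.
\end{equation}

Make an almost isometric linear change of coordinates so that, at the center of $D$,
$A=I$ and $Z$ is parallel to $e_1$. Let $\Phi=4(\partial v)^2$. We freeze $A$ in
\eqref{eq-inner}. This gives $\bar\partial\Phi=\dv G+G'/\ell$ in $8D$, where the
measures $G,G'$ have mass at most $C(\boE+\ell\nu)(8D)$. So $\Phi$ is the sum of a
Calder\'on--Zygmund transform of $G$, the Cauchy transform of $G'/\ell$, and a
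holomorphic function which is $\lesssim q^2/\ell^2$ on $6D$. The maximal function of a
singular integral, taken with smooth kernels, is of weak type $(1,1)$ \cite{stein}.
Hence the smooth maximal function of $\Phi$ satisfies the bound \eqref{eq-weak}.

Now $|\nabla v|^2=2(\partial_1v)^2-{\rm Re}\,\Phi$. Also
$|\partial_1v|\leq C|\dot v|/r+o(|\nabla v|)$ and $|\psi'v|/r\lesssim q$. Therefore
$$\nu\leq C\boS-2\,{\rm Re}\,\Phi\,dz+q^{3/2}dz,\qquad
\tilde\nu\leq C(\nu+\beta)+q^{3/2}dz.$$
Convolving these inequalities with positive smooth kernels gives \eqref{eq-weak}.

\medskip

Fix $\epsilon>0$, and then a small $\lambda_0\leq\epsilon$. We estimate
$\int_V\tau^3$ over $2D$. On the set $\{M\leq\lambda_0^2\}$, the measure $\tilde\nu$ is
absolutely continuous with density at most $M$, and $\tau^2\leq M$ almost everywhere
above it. By \eqref{eq-weak}, this set contributes at most
$$q^{1/2}\tilde\nu(2D)+\int_{\{q<M\leq\lambda_0^2\}\cap 2D}M^{3/2}
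\leq q^{1/2}\tilde\nu(2D)+C\lambda_0\Lambda.$$
For each point of $\{M>\lambda_0^2\}\cap2D$, take the largest disk $D'$ centered there
with $\tilde\nu(\overline{D'})\geq\lambda_0^2\varrho^2$. Its radius is
$\varrho\lesssim q$. By Vitali's lemma, select disjoint disks $D'$ such that the disks
$5D'$ cover the set. They lie in $\{M>\lambda_0^2/5\}$, so
$\lambda_0^2\sum\varrho^2\leq C\Lambda$. By maximality,
$\tilde\nu(20D')\leq400\lambda_0^2\varrho^2$.

Cover $5D'\times\R$ by balls of radius $\varrho$ with bounded overlap. If $\lambda_0$
is small enough, lemma \ref{lemma-cubic} applies in each of them. Since
$\tau=|\nabla^Vx_3|+o(1)$, it gives, for each such ball $B$,
$$\int_B\tau^3\leq C\epsilon\int_{2B}\tau^2+o(\varrho^2).$$
By the Besicovitch theorem we may use a subfamily of all these balls with bounded
overlap. The last terms then sum to $o(1)$ times the mass of $V$ over
$\bigcup20D'$, which is at most $C\sum\varrho^2+\beta(8D)$. (We take the balls centered
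on the support, so each has mass at least $\pi\varrho^2$.) So $\{M>\lambda_0^2\}$
contributes at most $(C\epsilon+o(1))\Lambda$.

By lemma \ref{lemma-lip}, $\boE(D)\leq C\int_{2D\times\R}\tau^3+q^{5/2}\ell^2$. We have
thus proved that
$$\boE(D)\leq C\epsilon\,(\boE+\boS+\ell\nu)(8D)+Cq^{1/2}\tilde\nu(2D)+q^{5/2}\ell^2.$$
The weight $e^{2\psi}$ is $\lesssim q^{-2}$ and varies by a bounded factor on $8D$.
Multiply by it and sum over a covering of $\boA$. The parts of the disks $8D$ outside
$\boA$ are negligible by \eqref{eq-upper}. We get $E\leq C\epsilon(E+S)$ up to a
negligible term. \cqfd

\subsection{Proof of proposition \ref{prop-decay}}
Let $W=\chi(t)e^{2\psi}$, where the cutoff $\chi$ equals $1$ on $\boA$ and vanishes for
$|t-t_*|\geq\Theta$. Let $\omega(t)=\int_{-\infty}^tW$. Then
$\omega\leq Ce^{2\psi}/N$ for $|t-t_*|\leq\Theta$, and $\omega$ is constant near the
origin. Put $f=e^\psi v$ and $U=\int_\boA f^2d\mu$, and note that
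$S=\int_\boA\dot f^2d\mu$. By \eqref{eq-upper}, the parts of the integrals below which
lie outside $\boA$ are negligible. We omit negligible terms.

The first variation of $V$ along $W(x_3-\sigma)e_3$ gives
$$\int W|\nabla v|_A^2\,dz=-2\int W\psi'v\dot v\,d\mu+O(E).$$
In particular $\int W\,d\nu\leq C(N^2U+S+E)$. Next, \eqref{eq-inner} with
$\xi=\omega Z$ gives
$$\frac12\int W|\nabla v|_A^2\,dz-\int W\dot v^2d\mu
=O\Big(E+\frac{r_0}N\int W\,d\nu\Big).$$
Combine the two and integrate by parts along $Z$ :
\begin{eqnarray*}
S+\frac12\int_\boA\psi''f^2d\mu
&=&\int W(\dot v^2+\psi'v\dot v)\,d\mu+O(r_0NU)\\
&\leq& CE+Cr_0(NU+S).
\end{eqnarray*}
Since $r_0=o(t_*^{-3})$, claim \ref{claim-error} and \eqref{eq-psi} allow us to absorb
the right side. Hence $L_*^{-3/2}U$ is negligible.

On the other hand, $\int_{D_{r_*}}v^2\geq r_*^2q^2/C$ by \eqref{eq-L2}. By
\eqref{eq-upper}, almost all of this integral comes from $D_{r_*}\cap\boA$, where
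$e^\psi\geq1/q$. So $U\geq1/C$, a contradiction. \cqfd

\section{Proof of the theorems}
\subsection{Proof of theorem \ref{theorem1}}
Take $p=0$. Let $H(r)^2$ be the minimum of
$r^{-2}\int_{B(0,r)}(x_3-\sigma)^2d\|V\|$ over all orthonormal frames and all minimal
functions $\sigma$ on $D_r$ with $|\nabla\sigma|\leq1$. The function $rH(r)$ is
nondecreasing, and $\liminf_{r\to 0}H(r)/r=0$ by hypothesis. If $H(r)=0$ for some $r$,
then $V$ is a double minimal disk near $0$. So we assume that $H>0$.

Consider a sequence $r\to0$ with $h=H(r)/r\to0$. Then $V/r$ converges to a cone of
density two contained in a smooth surface, that is, a double plane. We rotate it to be
horizontal. If $H(\lambda_0r)=O(H(r))$, then by \eqref{eq-height}, hypothesis
\ref{hyp1} holds in $D_{\lambda_0}$. Moreover
\begin{equation}
\label{eq-HI}
H(\lambda r)^2/(hr)^2\to I(\lambda)\quad\mbox{for }\lambda<\lambda_0,
\end{equation}
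and the lower limit is at least $I(\lambda_0)$ for $\lambda=\lambda_0$. The upper bound
in \eqref{eq-HI} comes from remark \ref{remark-m}. For the lower bound, note that the
optimal graph has slope $o(1)$ away from the boundary of the ball. So the distances of
$(z,u^+)$ and $(z,u^-)$ to it sum to at least $(1-o(1))(u^+-u^-)$. This argument proves
\eqref{eq-HI} whenever $V/r$ satisfies hypothesis \ref{hyp1} in $D_{\lambda_0}$, for any
choice of $h$.

\begin{claim}
\label{claim-three}
Let $\alpha>0$ with $2\alpha$ not an integer. If $r$ and $H(r)/r$ are small enough, then
$H(2r)\leq2^\alpha H(r)$ implies $H(r)\leq2^\alpha H(r/2)$.
\end{claim}
Proof. Otherwise we get a limit with $I(1)=1$, $I(2)\leq4^\alpha$ and
$I(\frac12)\leq4^{-\alpha}$. This contradicts lemma \ref{lemma-convex}. \cqfd

\begin{claim}
\label{claim-lower}
If $r$ and $H(r)/r$ are small enough, then $H(2r)>2^{3/4}H(r)$.
\end{claim}
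Proof. Let $\epsilon$ be the threshold of claim \ref{claim-three} for
$\alpha=\frac34$. If the inequality fails, halve $r$ repeatedly. The ratio $H(r)/r$ is
multiplied by at least $2^{1/4}$ each time, until we reach $r'\leq r$ with
$H(r')>\epsilon r'$ and $H(2r')\leq2^{3/4}H(r')$. If this happened for a sequence
$r'\to0$, some tangent cone would satisfy $H(1)\geq\epsilon$ and
$H(2)\leq2^{3/4}H(1)$. But for a cone, $H$ is linear. \cqfd

\noindent{\em First case : there is a sequence $r\to0$ with $H(r)/r\to0$ and
$H(2r)\leq2^{5/4}H(r)$.}
By the two claims, the ratio of consecutive values of $H$ stays between $2^{3/4}$ and
$2^{5/4}$ on a number of dyadic scales which tends to infinity. Blow up at the middle
one. We get $w\not\equiv0$ on $\R^2$ with $w(0)=0$ and
$I(\lambda)=O(\lambda^{5/2})$ at infinity. So
$\int_{D_\lambda}|\nabla w|^2=O(\lambda^{5/2})$, and $(\partial w)^2$ is constant. After
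a rotation, $w=a|s|$ with $a>0$.

Make $m=0$ on $D_3$, and let $g_1,g_2$ be the minimal functions with the boundary
values of $\sigma\pm has$. By propositions \ref{prop-sheets} and \ref{prop-isolated},
hypothesis \ref{hyp2}(A) holds with $\theta=h$. Suppose that the second conclusion of
proposition \ref{prop-chain} holds. The origin has density two, so it is within
$O(\rho)$ of $\gamma$. The blow-up at the origin at the scale $\rho$ has
$w(0)\geq c>0$, so $I(2\lambda)/I(\lambda)\to1$ as $\lambda\to0$. By \eqref{eq-HI}, this
contradicts claim \ref{claim-lower}. Hence $V$ is the sum of two minimal graphs near
$0$.

\medskip

\noindent{\em Second case : there is no such sequence.}
Starting from a scale where $H(r)/r$ is small, we obtain $H(r)=O(r^{5/4})$. The normals
of the optimal graphs at the scales $r$ and $2r$ differ by $O(r^{1/4})$ near the origin.
So the tangent plane is unique, and we take it horizontal. Then
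$H(r)\leq\bar H(r)\leq CH(4r)$.

Let $r_k=2^{-k}$. By proposition \ref{prop-decay}, the lower limit $2^\alpha$ of
$H(2r_k)/H(r_k)$ is finite. By claim \ref{claim-three}, it is a limit. By lemma
\ref{lemma-convex}, any sequence of scales $r_k$ has a subsequence for which $w$ is, up
to a rotation, a positive multiple of $|{\rm Im}\,z^\alpha|$. Here $2\alpha\geq3$ is an
integer.

Define the {\em gap} at $z$ as the diameter of the part of the support over $z$, or $0$
if this part is empty. Consider the arcs of circles centered at $0$, of angle
$3\pi/2\alpha$ and radius between $r_k$ and $2r_k$. Let $b_k$ be the supremum, over
these arcs, of the infimum of the gap on the arc.

\begin{claim}
\label{claim-gap}
For large $k$, $b_{k+1}\geq\frac34b_k$. If moreover $b_k=0$, then over
$\{r_k\leq|z|\leq2r_k\}$, $V$ is locally the sum of two distinct minimal graphs with
small slope.
\end{claim}
Proof. It suffices to prove this along a subsequence of any sequence of indices.
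Rescale so that $r_k=1$. Away from the $2\alpha$ rays where $w=0$, proposition
\ref{prop-isolated} applies, and the gap is at least $h/C$. Cover the part
$\frac14\leq|z|\leq4$ of one ray by finitely many small overlapping disks. As in the
first case, proposition \ref{prop-chain} applies on each of them after a dilation. Let
$\kappa=0$ if its first conclusion holds. Otherwise let $\kappa$ be the length
$2c\theta\rho$, brought back to the present scale.

Consider the arcs which cross the ray inside such a disk, and the infimum of the gap on
their portion near the ray. If $\kappa=0$, this infimum is zero, because the two graphs
cross. If $\kappa>0$, it is at most $(1+o(1))\kappa$. This is point 1 of proposition
\ref{prop-sheets}, applied to the blow-up where the arc meets $\gamma$.

Conversely, if $\kappa>0$, there are arcs close to any given radius on which this
infimum is at least $(1-o(1))\kappa$. Indeed, use point 2 in the blow-up, with
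$\delta<c$. By Fubini's theorem we can choose arcs along which the functions
$(\bar u^\pm-\sigma)/\theta$ are bounded in $H^1$ and converge in $L^2$, hence uniformly
on bounded sets. Farther from $\gamma$, the gap is at least $\theta d/C$.

It follows that the numbers $\kappa$ of two overlapping disks are both zero or have
ratio $1+o(1)$. Each arc in the definition of $b_k$ crosses a ray, and each ray is
crossed by arcs which stay away from the others. So $b_k$ and $b_{k+1}$ are both
$1+o(1)$ times the largest $\kappa$. Both statements follow. \cqfd

Since $b_k=O(2^{-k})$, the claim forces $b_k=0$ for all large $k$. So over a punctured
disk, $V$ is locally the sum of two distinct minimal graphs with small slope. These
graphs are analytic, so they fit together into an immersed minimal surface which covers
the punctured disk twice. The projection is quasiconformal, so each component is
conformally a punctured disk. Its conformal harmonic parametrisation is bounded, and
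extends to the puncture. We obtain two embedded minimal disks if the covering is
trivial, and a branched one otherwise. \cqfd

\subsection{Proof of theorem \ref{theorem2}}
By lemma \ref{lemma-cone}, a tangent cone at the given point is a plane, a double plane,
or the sum of two distinct planes. The first case is Allard's theorem and the second is
theorem \ref{theorem1}. In the third, write the planes as $x_3=\pm\theta s$ with
$\theta\leq1$. The rescalings of $V$ which converge to this cone satisfy hypothesis
\ref{hyp2}(B). The origin has density two, so no blow-up at the origin is a Scherk
surface. This excludes the second conclusion of proposition \ref{prop-chain}, and $V$ is
the sum of two minimal graphs. \cqfd

\subsection{Proof of corollary \ref{corollary1}}
We may assume that $0$ is in the closure of $M$. Cutting off at the radii given by the
hypothesis, we see that $M$ is stationary in the whole ball. Its density at $0$ is less
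than three. Its boundary mod 2 is a one dimensional flat chain supported at a point, so
it vanishes. By theorem \ref{theorem2}, $M$ is classical at $0$.

Two minimal disks through $0$ coincide or meet along curves issuing from $0$. The two
sheets of a branched disk are exchanged around $0$, so they meet over every small
circle. Both are excluded because $M$ is embedded. Hence the closure of $M$ is an
embedded disk near $0$. \cqfd

\end{document}
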